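\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathsf X}
\newcommand{\Lp}{\mathsf L}
\newcommand{\UU}{\mathfrak U^\imath}
\newcommand{\Ud}{\dot{\mathbf U}^\imath}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\bk}{\mathbf k}
\newcommand{\one}{\mathbf 1}
\newcommand{\Sh}{\mathcal S}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\lead}{\operatorname{top}}
\newcommand{\eu}[2]{\langle #1,#2\rangle}

\title{Simple characters of 2-iquantum groups and icanonical bases}
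\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, over $\C$, the indecomposable 1-morphisms of the 2-iquantum group of any loop-free quiver with an orientation-reversing involution give the icanonical basis. This determines the graded characters of the simple modules.
\end{abstract}
\maketitle

\section{Introduction}

When a family of algebras categorifies a Lie-theoretic object, the central problem is to identify the basis given by the indecomposable projective modules. This basis determines the dimensions of the simple modules and the decomposition numbers. For cyclotomic Hecke algebras over $\C$ it is the canonical basis, by Ariki's theorem \cite{Ari}. Varagnolo--Vasserot \cite{VV} and Rouquier \cite{Rou} proved the same for quiver Hecke algebras of all symmetric types. We prove the corresponding theorem for the algebras of Brauer type attached to quivers with involution.

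Rui and Song \cite{RS} expressed decomposition numbers of Birman--Murakami--Wenzl algebras through tilting modules for quantum groups of classical type. This method needs a Lie-theoretic category from which a character formula can be borrowed. The intrinsic structure behind algebras of Brauer type was found later. Brundan, Wang and Webster \cite{BWW} attached to a quiver with involution a graded 2-category $\UU$, the \emph{2-iquantum group}. Cyclotomic Brauer categories are cyclotomic quotients of such 2-categories, by work of Gao, Rui, Song and Wu \cite{GRS,GRSW} and of Brundan, Savage and Webster \cite{BSW}.

By \cite{BWW}, the Grothendieck ring of $\UU$ is the integral form of the modified iquantum group $\Ud$. The indecomposable 1-morphisms give a basis of it, called the \emph{iorthodox basis}, but that theorem does not compute this basis. The natural candidate is the icanonical basis of Bao and Wang \cite{BW1,BW2}. The two bases are known to agree for ordinary quantum groups of finite type ADE \cite{Web} and in split rank one \cite{BWW2}; see \cite{BSWW} for related results in type AIII. Positivity is known in finite and affine type AIII \cite{LW,FL}, and for modified quantum groups of symmetric type \cite{FH}. Positivity alone does not identify the indecomposables, since the iorthodox basis is positive over every field.

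Our aim is to prove that \emph{over $\C$ the iorthodox basis equals the icanonical basis, for every finite loop-free quiver with an orientation-reversing involution $\tau$} (Theorem~\ref{main}). This is the class of 2-categories defined in the introduction of \cite{BWW}. It consists of the quasi-split symmetric Kac--Moody types in which any two $\tau$-fixed vertices are joined by an even number of edges, possibly zero. The case of an odd number of edges is not treated.

The proof uses Lagrangian subrepresentations of a large self-dual representation of the quiver. The Hecke correspondences between them are smooth only away from a bad locus, whose codimension grows with the size of the representation. After discarding certain simple perverse sheaves, the Hecke functors preserve semisimplicity. They then realize any prescribed finite part of $\UU$ fully faithfully. Several ingredients have precedents. Passing to large rank goes back to \cite{BLM}, localization away from a bad locus to Zheng \cite{Zh} and Li \cite{Li}, and Chern class formulae for bubbles to \cite{KL}. Self-dual quiver representations are used in \cite{VV2}.

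The paper is arranged as follows. Section~2 recalls $\UU$. In section~3, we compute the homology of spaces of loops of Lagrangians. In section~4, we construct the quotient categories and the Hecke functors. In section~5, we check the relations of $\UU$ and prove full faithfulness. The main theorem and the character formula are deduced in section~6.

\section{The 2-iquantum groups}

Throughout, $Q$ is a finite quiver without loops, with vertex set $I$ and $m_{ij}$ arrows $i\to j$, and $\tau$ is an involution of $I$ with $m_{ij}=m_{\tau j,\tau i}$. Put
\[
\eu ij=\delta_{ij}-m_{ij},\qquad a_{ij}=\eu ij+\eu ji,\qquad \varsigma_i=-\eu i{\tau i}.
\]
Let $X$ be a weight lattice with a compatible involution $\tau$, simple roots $\alpha_i$ and coroots $h_i$. Let $X^\imath=X/(1+\tau)X$. For $\mu\in X^\imath$ with lift $\hat\mu$, put $\mu_i=(h_i-h_{\tau i})(\hat\mu)$. For a word $\bi=(i_1,\dots,i_r)$ in $I$, write $|\bi|=r$.

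Let $\Ud$ be the modified iquantum group with the parameters of \cite{BWW}. It has generators $b_i1_\mu$, and we write $b_\bi=b_{i_r}\cdots b_{i_1}$. Put $t=q^{-1}$. We use the following facts from \cite{BW1,BW2}.
\begin{itemize}
\item The icanonical basis is a basis of the $\Z[t,t^{-1}]$-form of $\Ud$. It is fixed by the bar involution, which also fixes every $b_\bi1_\mu$.
\item Filter $\Ud1_\mu$ by the length of monomials. The associated graded space is Lusztig's algebra $\mathbf f$, and the leading terms of the icanonical basis are the canonical basis of $\mathbf f$.
\item There is a symmetric bilinear form with $(b,b')\in\delta_{bb'}+t\Z[[t]]$ for icanonical basis elements $b,b'$. It is the limit of the contravariant forms on integrable highest weight modules, whose icanonical bases have this property.
\end{itemize}

The 2-category $\UU$ is $\C$-linear and graded. It has objects $\mu\in X^\imath$ and generating 1-morphisms $B_i:\mu\to\mu-\alpha_i$. Write $B_\bi=B_{i_r}\cdots B_{i_1}$. The generating 2-morphisms are
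\begin{itemize}
\item dots $y:B_i\to B_i$, of degree $2$;
\item crossings $\psi_{ij}:B_iB_j\to B_jB_i$, of degree $-a_{ij}$;
\item cups $\eta_i:1_\mu\to B_{\tau i}B_i1_\mu$ and caps $\epsilon_i:B_{\tau i}B_i1_\mu\to1_\mu$, of degree $1+\varsigma_i-\mu_i$;
\item for $i\ne\tau i$, the coefficients of a polynomial $f_i(u)\in\End(1_\mu)[u]$, the fake bubbles.
\end{itemize}
For $i=\tau i$ put $f_i(u)=-1/(2u)$. In all cases let
\[
\mathcal B_i(u)=f_i(u)+\sum_{n\ge0}\epsilon_i(1\otimes y^n)\eta_i\,u^{-n-1}.
\]
Let $Q_{ij}(u,v)=(u-v)^{m_{ij}}(v-u)^{m_{ji}}$ for $i\neq j$, let $Q_{ii}=0$, and let $Q^\imath_{ij}=(-1)^{\delta_{i,\tau j}}Q_{ij}$. The relations are as follows.
\begin{enumerate}
\item[(R1)] The zigzag relations hold, and strings slide past cups and caps (the pitchfork relations). A dot passes a cup or a cap at the cost of a sign.
\item[(R2)] $(y\otimes1)\psi_{ij}-\psi_{ij}(1\otimes y)=\psi_{ij}(y\otimes1)-(1\otimes y)\psi_{ij}=\delta_{ij}-\delta_{i,\tau j}\,\eta_i\epsilon_j$.
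\item[(R3)] $\mathcal B_i(u)=\zeta_i(\mu)\mathcal O_i(u)$, where $\mathcal O_i(u)$ has leading term $u^{\varsigma_i-\mu_i}$, and
\begin{gather*}
\mathcal O_{\tau i}(u)\mathcal O_i(-u)=(-1)^{\varsigma_i-\mu_i}u^{-a_{i,\tau i}},\\
\mathcal O_i(u)\otimes1_{B_j}=(u-y)^{a_{ij}}(u+y)^{-a_{\tau i,j}}\otimes\mathcal O_i(u).
\end{gather*}
\item[(R4)] $\psi_{\tau i,i}\eta_i=(f_i(y)\otimes1)\eta_{\tau i}$ if $i\ne\tau i$, and $\psi_{ii}\eta_i=0$ if $i=\tau i$.
\item[(R5)] $\psi_{ji}\psi_{ij}=Q^\imath_{ij}(y\otimes1,1\otimes y)+\cdots$.
\item[(R6)] The braid relation of the quiver Hecke algebra with parameters $Q^\imath_{ij}$ holds, up to terms $\cdots$.
\end{enumerate}
The terms $\cdots$ are explicit combinations of crossing-free diagrams which factor through shorter words. Their form will not matter. The scalars $\zeta_i(\mu)$ are given in \cite{BWW}. For $i=\tau i$ one has $\zeta_i(\mu)=-\frac12(-1)^{h_i(\hat\mu)}$. For $i\neq\tau i$ we only need
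\begin{equation}\label{zeta}
\zeta_i(\mu-\alpha_j)=(-1)^{m_{ji}+m_{\tau j,i}}\zeta_i(\mu),\qquad
\zeta_i(\mu)\zeta_{\tau i}(\mu)=-(-1)^{\mu_i}2^{-a_{i,\tau i}}.
\end{equation}

A diagram is \emph{reduced} if it has no closed string, no string crosses itself, and no two strings cross twice.

\begin{theorem}[\cite{BWW}]\label{bww}
\begin{enumerate}
\item $\End(1_\lambda)$ is the commutative algebra generated by the coefficients of the $\mathcal O_i(u)$, subject only to the product relation in \textup{(R3)}. It is non-negatively graded, with $\C$ in degree zero.
\item For each matching of the letters of $\bi$ and $\bj$ compatible with the labels, choose a reduced diagram and a point on each of its strings. These diagrams, with arbitrary numbers of dots at the chosen points, form a basis of $\Hom(B_\bi1_\lambda,B_\bj1_\lambda)$ over $\End(1_\lambda)$. Modulo diagrams with fewer crossings, the choices only affect signs, and a non-reduced diagram without closed strings is zero.
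\item The split Grothendieck ring of the graded Karoubi envelope of $\UU$ is the integral form of $\Ud$, with $[B_i1_\lambda]=b_i1_\lambda$. The graded rank of the module in \textup{(2)}, as a series in $t$, is $(b_\bi1_\lambda,b_\bj1_\lambda)$.
\end{enumerate}
\end{theorem}

We write $\overline{\Hom}$ for the quotient of $\Hom(B_\bi1_\lambda,B_\bj1_\lambda)$ by the elements of positive degree in $\End(1_\lambda)$. It is bounded below and finite dimensional in each degree.

\section{Loops of Lagrangian subrepresentations}

In sections 3--5, we fix $\lambda\in X^\imath$, a large integer $R$, and $N\gg R$. The symbol $O(1)$ denotes a quantity bounded independently of $N$. A degree is \emph{low} if it is at most $N/2$.

Choose integers $n_i=N+O(1)$ with $n_i-n_{\tau i}=\lambda_i$, and with $n_i\equiv h_i(\hat\lambda)\pmod2$ if $i=\tau i$. Let $P$ be the representation of $Q$ freely generated by $n_i$ vectors at each vertex $i$. It is graded by path length, with finite dimensional components. Let $P^\vee$ be its graded dual. We write $P_{\ge s}$ and $P^\vee_{\ge s}$ for the sums of the components of length at least $s$. Put $W=P\oplus P^\vee$, and grade it by $I$ so that the natural symmetric form $v\cdot w$ pairs $W_i$ with $W_{\tau i}$.

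Extend $\tau$ to an involution of the arrows which sends arrows $i\to j$ to arrows $\tau j\to\tau i$ and fixes every arrow $i\to\tau i$. A family $x$ of maps $x_h:W_i\to W_j$, one for each arrow $h:i\to j$, is \emph{self-dual} if $x_hv\cdot w=-v\cdot x_{\tau h}w$. Thus a fixed arrow carries a skew form. Let $x^0$ be the self-dual family which extends the action on $P$ and preserves $P^\vee$.

\begin{definition}
For $0\le s\le R$, let $\bar\X_s$ be the set of pairs $(x,V)$ such that
\begin{enumerate}
\item $x$ is self-dual and $x-x^0$ kills $P_{\ge s}+P^\vee_{\ge R}$;
\item $V=V^\perp$ is an $I$-graded, $x$-stable subspace of $W$ containing $P_{\ge s}$.
\end{enumerate}
We call $V$ \emph{good at $i$} if $\bigoplus_{h:k\to i}V_k\to V_i$ is injective. We call it \emph{good} if it is good at every vertex, and \emph{bad} otherwise. Let $\X_s\subset\bar\X_s$ be the good locus.
\end{definition}

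Stability of $V$ says that the forms $x_hv\cdot w$ vanish on $V/P_{\ge s}$. So $\bar\X_s$ is an affine space bundle over the variety of graded Lagrangians in $P_{\ge s}^\perp/P_{\ge s}$. It is smooth, and it is closed in $\bar\X_{s+1}$. The variety $\X_0=\bar\X_0$ is an affine space on which $V=P$. Let $d_0$ be its dimension.

Since $P$ is free, the map in the definition has the same kernel and cokernel as the map of finite rank bundles
\[
\bigoplus_{h:k\to i}(V/P_{\ge s})_k\longrightarrow(V/P_{\ge s+1})_i.
\]
So $\X_s$ is open. Let $T_i$ be the class of the target minus the source, and let $n_i(V)$ be its rank. Where $V$ is good at $i$, $T_i$ is the cokernel bundle. A \emph{variation at $V$} is a self-dual family $\xi$ which kills $V+P^\vee_{\ge R}$. Replacing $x$ by $x+\xi$ keeps $(x,V)$ in $\bar\X_s$ and does not change $x|_V$.

Let $s<R$. A \emph{step of type $i$} from $(x,V)\in\bar\X_s$ is a subrepresentation $H\subset V$ such that $L=V/H$ is one-dimensional and lies at the vertex $i$. Then $H\supset P_{\ge s+1}$. All $x_h$ vanish on the hyperbolic plane $H^\perp/H$, because $Q$ has no loops and a skew form on a line is zero. Hence the other Lagrangian $V'\supset H$ gives a point $(x,V')\in\bar\X_{s+1}$. We write the step as $V\to V'$. The line $V'/H=L^{-1}$ lies at $\tau i$, so the reverse step has type $\tau i$. The \emph{dot} of the step is $y=c_1(L^{-1})$.

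\begin{lemma}\label{step}
Let $V\to V'$ be a step of type $i$.
\begin{enumerate}
\item If $V$ or $V'$ is good, then $V$ is good at $i$. So near this step, the variety of steps is the bundle of hyperplanes in $T_i$, which is smooth of relative dimension $n_i(V)-1$.
\item $T_k(V')=T_k(V)-\eu ikL+\eu{\tau i}kL^{-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), note that $V_k=H_k\subset V'_k$ for all $k\ne i$. Part (2) follows from the definition of $T_k$.
\end{proof}

A \emph{path of type $\bi$} is a sequence of steps $V^0\to\cdots\to V^r$ of types $i_1,\dots,i_r$, with $x$ fixed. It is good if every $V^a$ is good. Put $d_\bi=\sum_a(n_{i_a}(V^{a-1})-1)$. Suppose that $V^0=P$ and $\mu=\lambda-\sum_a\alpha_{i_a}$. By Lemma~\ref{step}(2),
\begin{equation}\label{ranks}
\begin{gathered}
n_k(V^r)=N+O(1),\qquad n_k(V^r)-n_{\tau k}(V^r)=\mu_k,\\
n_k(V^r)\equiv h_k(\hat\mu)\pmod 2\quad\text{if }k=\tau k.
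\end{gathered}
\end{equation}

Let $\Lp_\bk$ be the variety of \emph{loops} of type $\bk$, that is, paths which start in $\X_0$ and return to $P$. We always assume $|\bk|\le2R$. For a step $V\to V'$, the image of $P\cap H^\perp$ in $H^\perp/H$ is an isotropic line. So one of $V\cap P$ and $V'\cap P$ is a hyperplane in the other. Call the step \emph{rising} if the intersection with $P$ shrinks, and \emph{falling} otherwise. A loop has even length $2r$ and has $r$ rising steps. Therefore $A=\bigcap_aV^a$ is a subrepresentation of $P$ of codimension $r'\le r$. The loop is \emph{generic} if $r'=r$.

\begin{lemma}\label{dim}
If $|\bk|=2r$, then $\dim\Lp_\bk\le d_0+rN+O(1)$. The loops which are not generic, or not good, form a closed subset of dimension at most $d_0+(r-1)N+O(1)$.
\end{lemma}
\begin{proof}
The representation $M=P/A$ depends on $O(1)$ parameters, and $\dim\Hom_Q(P,M)=r'N+O(1)$. The $V^a$ are determined by their images in $A^\perp/A$, which has dimension $2r'$. So the possible sequences $(V^a)$ depend on at most $r'N+O(1)$ parameters. This proves the assertions on all loops and on non-generic loops.

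Now fix the sequence and one member $V$ of it. It suffices to show that the $x\in\X_0$ for which $V$ is bad at a vertex $k$ lie in codimension at least $N-O(1)$. Let $C$ be a graded complement of $V\cap P$ in $V$. Since $P$ is good, badness gives a non-zero tuple $(c_h)\in\bigoplus_{h:j\to k}C_j$ with $\sum_hx_hc_h\in(P_{\ge1})_k$. The tuple depends on $O(1)$ parameters. For a fixed tuple, the condition on $x$ is affine linear, with linear part
\[
\xi\longmapsto\sum_h\xi_hc_h\in(P/P_{\ge1})_k.
\]
Choose $h$ with $c_h\ne0$, and vary only $\xi_h$ and $\xi_{\tau h}$. If $h\neq\tau h$, then $\tau h$ does not end at $k$, and the linear part is onto. If $h=\tau h$, then $\xi_h$ is an arbitrary skew form, and the image has codimension at most one. So the rank is at least $n_k-1$.
\end{proof}

\begin{lemma}\label{normal}
Take a generic loop, and regard each $V^c$ as a subspace of $U=A^\perp/A$. There are a unique matching $D$ of $\{1,\dots,2r\}$ and a homogeneous hyperbolic basis $\{e_\gamma,f_\gamma\mid\gamma\in D\}$ of $U$ with the following property. For each chord $\gamma=\{a<b\}$, the space $V^c$ contains $f_\gamma$ if $a\le c<b$, and contains $e_\gamma$ otherwise. In particular $k_b=\tau k_a$.
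\end{lemma}
\begin{proof}
Let $a$ be the last rising step. By genericity, $\bigcap_{c<a}V^c$ is a line, spanned by a homogeneous vector $e\notin V^a$. All later steps are falling. So there is $b>a$ such that $e\notin V^c$ exactly when $a\le c<b$. For these $c$ we have $V^c\subset V^a+(V^{b-1}\cap V^0)$. This sum does not contain $e$, because $e\in V^0$ and $V^a\cap V^0\subset V^{b-1}$. Taking orthogonals, we find a homogeneous $f\in\bigcap_{a\le c<b}V^c$ with $e\cdot f=1$.

Every $V^c$ contains $e$ or $f$, so it splits along $U=\langle e,f\rangle\oplus\langle e,f\rangle^\perp$. In the second summand we get a loop of length $2r-2$ with zero intersection, and we conclude by induction. The matching is determined by the numbers $\dim V^c\cap V^{c'}$.
\end{proof}

We call $k_a$ the \emph{colour} of the chord $\{a<b\}$. Let $\deg D$ be the degree of a reduced diagram $1_\lambda\to B_\bk1_\lambda$ with matching $D$. Let $\Lp^\circ_\bk$ be the variety of good loops, and put
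\[
\mathcal H^k(\bk)=H^{BM}_{2d_0+d_\bk-k}(\Lp^\circ_\bk,\C).
\]
The dots $y_1,\dots,y_{2r}$ of the steps act on $\mathcal H(\bk)$ by cap product.

\begin{proposition}\label{loops}
In low degrees, $\mathcal H(\bk)$ is filtered, compatibly with the closure order on the strata indexed by the matchings $D$ in Lemma~\ref{normal}. The subquotient for $D$ is
\[
\C[y_1,\dots,y_{2r}]/(y_a+y_b\mid\{a,b\}\in D),
\]
with its generator in degree $\deg D$.
\end{proposition}
\begin{proof}
We have $d_\bk=2rN+O(1)$. By Lemma~\ref{dim}, we may replace good loops by generic loops without changing the low degrees. Let $\Lp_D$ be the stratum of generic loops with matching $D$.

Consider the model loop in the space $U$ with basis $e_\gamma,f_\gamma$. Let $G_D$ be the group of graded isometries preserving it, and let $E_D$ be the space of self-dual families preserving it. No two basis vectors lie in exactly the same $V^c$. So $G_D$ is the semidirect product of the diagonal torus $(\C^\times)^r$ and a unipotent group, and $E_D$ consists of nilpotent families.

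Let $\tilde\Lp_D\to\Lp_D$ be the $G_D$-bundle of identifications with the model. A point of $\tilde\Lp_D$ is obtained by choosing successively:
\begin{enumerate}
\item[(a)] $\bar x\in E_D$;
\item[(b)] a surjection of representations $P\to(V^0,\bar x)$, with kernel $A$;
\item[(c)] an extension of $P/A\cong V^0$ to a graded isometry $A^\perp/A\cong U$;
\item[(d)] $x\in\X_0$ inducing $\bar x$.
\end{enumerate}
In (b) we have an open subset of a vector space of dimension $\sum_\gamma n_{\text{colour}(\gamma)}$, whose complement has codimension at least $N-O(1)$. In (c) and (d) we have affine spaces. Hence $\Lp_D$ is smooth, and in degrees up to $N$ its cohomology is that of $BG_D$. This is the stated polynomial ring. It is even, so the long exact sequences of the stratification break up.

It remains to check that $d_\bk-2(\dim\Lp_D-d_0)=\deg D$. Each of the three quantities is a sum of contributions from single chords and from pairs of chords. For a pair, let $i$ be the colour of the chord which starts first, and let $j$ be the other colour. The contributions are:
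\[
\begin{array}{l|c|c|c}
&d_\bk&\dim\Lp_D-d_0&\deg D\\\hline
\text{single}&n_i+n_{\tau i}-1+\varsigma_i&n_i-1&1+\varsigma_i-\lambda_i\\
\text{disjoint}&0&0&0\\
\text{nested}&\eu ji-\eu ij+\eu{\tau i}j-\eu j{\tau i}&\eu{\tau i}j-\eu ij&a_{ij}-a_{\tau i,j}\\
\text{crossing}&\eu{\tau i}j-\eu j{\tau i}&\eu{\tau i}j&-a_{\tau i,j}
\end{array}
\]
The first column comes from Lemma~\ref{step}(2), and the last from the degrees of the generators. For the middle column, (c) and (d) contribute $\eu{\tau i}j$ for every pair $\gamma,\gamma'$. For a disjoint pair, the only root vector preserving the model loop is the one with $f_\gamma\mapsto e_{\gamma'}$. It contributes $-\eu{\tau i}j$ to $\dim E_D-\dim G_D$. For a nested pair it is the one with $e_\gamma\mapsto e_{\gamma'}$, which contributes $-\eu ij$. For a crossing pair there is none. The required equality holds in each row.
\end{proof}

\section{Hecke functors on quotient categories}

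Let $D_s$ be the derived category of constructible complexes of $\C$-vector spaces on $\X_s$ whose perverse constituents are of geometric origin \cite[6.2.4]{BBD}. We regard $D_s$ as a subcategory of $D_{s+1}$. We will use the decomposition theorem and the relative hard Lefschetz theorem \cite[6.2.5, 6.2.10]{BBD}.

\begin{lemma}\label{quot}
Let $\mathcal N\subset D_s$ consist of the complexes whose perverse constituents lie in a given set of simple perverse sheaves. Suppose that $\Hom^k(K,\Sh)=0$ for all $\Sh$ in this set and all $k\le m$. If $K'\in{}^pD^{\ge0}$, then
\[
\Hom^k_{D_s}(K,K')\longrightarrow\Hom^k_{D_s/\mathcal N}(K,K')
\]
is bijective for $k<m$. It is also bijective for $k=m$ if $K'$ is a simple perverse sheaf outside $\mathcal N$. In particular, simple perverse sheaves outside $\mathcal N$ have the same morphisms of degree $\le0$ in $D_s/\mathcal N$ as in $D_s$.
\end{lemma}
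\begin{proof}
The right side is the colimit of $\Hom^k(K,K'')$ over maps $K'\to K''$ with cone in $\mathcal N$. Since $\mathcal N$ is stable under truncation, those with $K''\in{}^pD^{\ge0}$ are cofinal. The cone then lies in $\mathcal N\cap{}^pD^{\ge-1}$. It lies in $\mathcal N\cap{}^pD^{\ge0}$ if $K'$ is simple and outside $\mathcal N$. Now use the long exact sequence.
\end{proof}

Let $\mathsf p$ and $\mathsf q$ be the source and target maps on the variety of good steps of type $i$ which start in $\X_s$. Define $D_s\to D_{s+1}$ by
\[
B_{i!}=\mathsf q_!\mathsf p^*[n_i(V)-1],\qquad B_{i*}=\mathsf q_*\mathsf p^*[n_i(V)-1],
\]
where $V$ is the source. Let $\one=\C_{\X_0}[d_0]$, and put $K_\bi=B_{\bi!}\one$ and $K^\vee_\bi=B_{\bi*}\one$. These are the two direct images of the constant perverse sheaf on the smooth variety of good paths from $\X_0$. They are Verdier dual to each other.

For any map $\pi:Z\to Y$, the bound on the cohomology of the fibres gives $\pi_!\C_Z\in{}^pD^{\le\dim Z\times_YZ}$. Two paths with the same ends form a loop. So Lemma~\ref{dim} gives
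\begin{equation}\label{amp}
K_\bi\in{}^pD^{\le O(1)},\qquad K^\vee_\bi\in{}^pD^{\ge-O(1)}.
\end{equation}

\begin{definition}
Fix a sufficiently large constant $C=O(1)$. A simple perverse sheaf $\Sh\in D_s$ is \emph{$s$-negligible} if
\[
\Hom^k(K_\bj,\Sh)=0\qquad\text{for all $|\bj|<R-s$ and $k\le N-C(s+1)$.}
\]
Let $\mathcal N_s$ consist of the complexes whose perverse constituents are all $s$-negligible. Put $\mathcal D_s=D_s/\mathcal N_s$.
\end{definition}

Note that $\mathcal N_s\subset\mathcal N_{s+1}$. From now on we assume $s<R/2$.

\begin{proposition}\label{hecke}
The functors $B_{i!}$ and $B_{i*}$ induce functors $\mathcal D_s\to\mathcal D_{s+1}$, and the natural map between these is an isomorphism. Call this functor $B_i$. If $\Sh$ is a simple perverse sheaf, then $B_i\Sh$ is a direct sum of shifted simple perverse sheaves. The graded multiplicity of each of them is a sum of quantum integers $[n]=q^{n-1}+q^{n-3}+\dots+q^{1-n}$.
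\end{proposition}
\begin{proof}
Let $\jmath$ be the inclusion of the good locus. Consider the steps of type $i$ with arbitrary source in $\bar\X_s$ and good target. On this variety $\mathsf q$ is projective over $\X_{s+1}$, and $\mathsf p$ is smooth by Lemma~\ref{step}(1). Put $F=\mathsf q_*\mathsf p^*[n_i(V)-1]$. Then $B_{i!}=F\jmath_!$ and $B_{i*}=F\jmath_*$. If $\bar\Sh$ is a simple perverse sheaf on $\bar\X_s$, then $F\bar\Sh$ is a sum of shifted simple perverse sheaves. By hard Lefschetz, the multiplicities are sums of quantum integers.

We claim that
\begin{equation}\label{claim}
\jmath^*\mathcal G\in\mathcal N_s\quad\Longrightarrow\quad F\mathcal G\in\mathcal N_{s+1}.
\end{equation}
We may assume that $\mathcal G=\bar\Sh$ is simple. Let $|\bj|<R-s-1$. By adjunction on $\bar\X_R$ and \eqref{ranks},
\[
\Hom^k(K_\bj,F\bar\Sh)=\Hom^{k+O(1)}(K',\bar\Sh).
\]
Here $K'$ is the direct image with compact supports from the paths of type $(\bj,\tau i)$ which are good except possibly at the last vertex. There is a triangle $\jmath_!K_{(\bj,\tau i)}\to K'\to K''$, in which $K''$ comes from the paths with bad last vertex. The second estimate of Lemma~\ref{dim} gives $K''\in{}^pD^{\le-N+O(1)}$. So $\Hom^k(K'',\bar\Sh)=0$ for $k\le N-O(1)$. The first term of the triangle is controlled by the hypothesis on $\jmath^*\bar\Sh$. If $C$ is large, we get
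\[
\Hom^k(K_\bj,F\bar\Sh)=0\qquad\text{for }k\le N-C(s+2).
\]
By hard Lefschetz, each constituent $\Sh'$ of $F\bar\Sh$ occurs as a summand $\Sh'[e]$ with $e\ge0$. So $\Sh'$ is $(s+1)$-negligible, which proves \eqref{claim}.

By \eqref{claim}, both functors preserve negligible objects, and the maps $F\jmath_!\Sh\to F\jmath_{!*}\Sh\to F\jmath_*\Sh$ are isomorphisms in $\mathcal D_{s+1}$. The proposition follows.
\end{proof}

\begin{corollary}\label{homs}
Let $|\bi|,|\bj|\le s$. For low $k$,
\[
\Hom^k_{\mathcal D_s}(B_\bi\one,B_\bj\one)=\Hom^k_{D_s}(K_\bi,K^\vee_\bj)=H^{BM}_{2d_0+d_\bi+d_\bj-k}(\Lp^\circ_\bk),
\]
where $\bk$ is $\bi$ followed by the reverse of $\tau\bj$.
\end{corollary}
\begin{proof}
The first equality follows from Lemma~\ref{quot} and \eqref{amp}. The second is base change.
\end{proof}

We recall the theorem of Varagnolo and Vasserot \cite[Theorem~3.6]{VV}. On the stack of representations of $Q$, let $\mathcal L_\bi$ be Lusztig's direct image from the stack of composition series of type $\bi$. Then $\mathcal R=\bigoplus\operatorname{Ext}^*(\mathcal L_\bi,\mathcal L_\bj)$ is the quiver Hecke algebra. Its dots are Chern classes of the composition factors. A crossing is the fundamental class of the pairs of series which agree except at one place, where the two-dimensional subquotient is semisimple. For $i\ne j$, the square of a crossing is the Euler class of $\Hom(L_i,L_j)^{m_{ij}}\oplus\Hom(L_j,L_i)^{m_{ji}}$. So with our dots $c_1(L^{-1})$, the parameters are the $Q_{ij}$.

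\begin{lemma}\label{top}
Let $|\bi|=|\bj|=r\le s$. In low degrees there are maps
\[
\lead:\Hom_{\mathcal D_s}(B_\bi\one,B_\bj\one)\longrightarrow\mathcal R,
\]
which respect composition and kill the morphisms factoring through shorter words. Suppose that $\delta$ has degree $O(1)$, that $\lead(\delta)=0$, and that $y_{w(a)}\delta=\delta y_a$ for some permutation $w$ and all $a$. Then $\delta=0$.
\end{lemma}
\begin{proof}
Remove from $\X_s$ the ends of all paths from $\X_0$ which have length less than $r$, or have length $r$ and are not good. Let $\mathsf O$ be the open set which remains. Over $\mathsf O$, the map $K_\bi\to K_\bi^\vee$ is an isomorphism, and the complexes of shorter words vanish.

Let $V\in\mathsf O$ be the end of a path of length $r$, and let $A=V\cap P$. Then $M=P/A$ has dimension $r$. The paths of length $r$ to $V$ correspond to the composition series $(A^a/A)$ of $M$, by $V^a=A^a+(V\cap(A^a)^\perp)$. As in (b)--(d) of the proof of Proposition~\ref{loops}, the map $(x,V)\mapsto M$ to the stack of nilpotent representations is smooth. Up to a common shift, $K_\bi|_{\mathsf O}$ is the pullback of $\mathcal L_\bi$.

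The group $\Hom_{\mathsf O}(K_\bi,K^\vee_\bj)$ is the homology of the loops with midpoint in $\mathsf O$. By Lemma~\ref{dim}, in low degrees this is the homology of the open union of the strata $\Lp_D$ in which every chord joins $\bi$ to $\bj$. On each such stratum, pullback is the isomorphism with $H^*(BG_D)$ used above. So pullback identifies $\operatorname{Ext}^*(\mathcal L_\bi,\mathcal L_\bj)$ with $\Hom_{\mathsf O}(K_\bi,K_\bj^\vee)$ in low degrees. We define $\lead$ by restriction to $\mathsf O$.

To see that $\lead$ respects composition, let $\mathcal N'\subset\mathcal N_s$ consist of the objects which vanish on $\mathsf O$. For words of length at most $r$, the cone of $K_\bi\to K^\vee_\bi$ lies in $\mathcal N'$. By Lemma~\ref{quot}, the low degree morphisms between these objects are the same in $D_s/\mathcal N'$ as in $\mathcal D_s$. Restriction to $\mathsf O$ is a functor on $D_s/\mathcal N'$.

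Finally, the kernel of $\lead$ is filtered by the polynomial rings of Proposition~\ref{loops} for the remaining matchings $D$. Such a $D$ has a chord with both ends in $\bi$, say one end at $a$. In its polynomial ring, the dot at $a$ is linearly independent of all the dots of $\bj$. So $\delta\mapsto y_{w(a)}\delta-\delta y_a$ is injective on that subquotient. The last assertion follows.
\end{proof}

\section{A geometric 2-representation}

Let $Z_\bi$ be the smooth variety of good paths of type $\bi$ starting in $\X_s$, and let $\pi$ record the two ends of a path. A Borel--Moore class on $Z_\bi\times_\pi Z_\bj$ is the same as a morphism $\pi_!\C\to\pi_*\C[*]$. Using these complexes as kernels, we get a map $B_{\bi!}\to B_{\bj*}$ of some degree. By Proposition~\ref{hecke}, this gives a natural transformation $B_\bi\to B_\bj$.

The class of the diagonal gives the identity. By base change, tensoring with an identity on either side, or decreasing $s$, corresponds to refined Gysin pullback of the class \cite[Chapter~6]{Ful}. We treat the shifts $[n_i(V)-1]$ as a regrading. Without them, all our morphisms have even degree, so interchanging them causes no signs.

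To compose such transformations we need a partial compactification. Let $\hat Z_\bi\supset Z_\bi$ be the variety of paths starting in $\X_s$ whose two ends are good.

\begin{lemma}\label{conv}
If $|\bi|\le3$, then $\hat Z_\bi$ is smooth. For words of length at most three, transformations given by algebraic classes are composed as follows: extend the classes to the varieties $\hat Z\times_\pi\hat Z$, convolve them, and restrict to good paths.
\end{lemma}
\begin{proof}
By Lemma~\ref{step}, the first and last steps are smooth, and so is the step $V^1\to V^2$ if $V^2$ is good. If $V^2$ is bad, then $V^2\ne V^0$. In that case let $v$ span $V^1/(V^0\cap V^1)$ and let $w$ span $V^2/(V^1\cap V^2)$. They are independent modulo $V^0$. The equations of the second step say that $x_hv'\cdot w=0$ for $v'\in V^1$. Those with $v'\in V^0\cap V^1$ are independent linear equations in $w$, because $V^0$ is good. They are unaffected by variations at $V^0$. The remaining equations $x_hv\cdot w=0$ are independent along these variations. So $\hat Z_\bi$ is smooth.

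The map $\pi$ is proper on $\hat Z_\bi$. So morphisms between the kernels $\pi_*\C_{\hat Z}$ are Borel--Moore classes, and they compose by convolution \cite[8.6]{CG}. The functor with kernel $\pi_*\C_{\hat Z_\bi}$ lies between $B_{\bi!}$ and $B_{\bi*}$. By \eqref{claim} and induction on $|\bi|$, it is isomorphic to both in the quotient.
\end{proof}

We now define the generators. The dot is multiplication by $y=c_1(L^{-1})$. Both $\eta_i$ and $\epsilon_i$ are given by the fundamental class of
\[
\Delta_i=\{V^0=V^2\}\subset\hat Z_{(i,\tau i)},
\]
which is the bundle of hyperplanes in $T_i$.

For the crossing $\psi_{ij}$, let $\Gamma_{ij}$ be the variety of the following data:
\begin{itemize}
\item paths $V^0\to V^1\to V^2$ of type $(j,i)$ and $V^0\to V^3\to V^2$ of type $(i,j)$, starting in $\X_s$;
\item a subrepresentation $A\subset\bigcap_aV^a$ such that $V^0/A$ has dimension vector $\alpha_i+\alpha_j$ and $x$ acts as zero on $U=A^\perp/A$.
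\end{itemize}
This definition is symmetric in the four Lagrangians. The subrepresentations $A$ with $V^0/A$ semisimple form a smooth family. The vanishing of $x$ on $U$ imposes $m_{\tau i,j}$ further equations, which are independent along variations at $V^0$. The Lagrangians of $U$ form two projective lines, one containing $V^0,V^2$ and the other $V^1,V^3$. Every point of the first line is graded if $i=\tau j$, and every point of the second is graded if $i=j$. Otherwise the line has exactly two graded points, and the types of the steps force $V^0\ne V^2$, respectively $V^1\neq V^3$. Hence $\Gamma_{ij}$ is smooth, and
\[
\dim\Gamma_{ij}-\dim\X_s=n_i(V^0)+n_j(V^0)-2+\eu{\tau i}j.
\]
We let $\psi_{ij}$ be given by the image of $[\Gamma_{ij}]$. By Lemma~\ref{step}(2) and \eqref{ranks}, all these transformations have the degrees prescribed in section~2. They are compatible with decreasing $s$, since $\Delta_i$ and $\Gamma_{ij}$ are smooth and their relative dimensions do not depend on $s$.

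\begin{proposition}\label{rel1}
After rescaling by non-zero constants, these transformations satisfy \textup{(R1)--(R4)}, for suitable $f_i(u)$. The elements of positive degree in $\End(1_\lambda)$ act as zero on $\one$.
\end{proposition}
\begin{proof}
\emph{Relation \textup{(R1)}.} Reversing a step changes the sign of its dot. For the zigzag and pitchfork relations we use Lemma~\ref{conv}. On the support of each convolution, the intermediate path consists of vertices of the resulting loop. So the calculation takes place on good paths.

The loci $V^0=V^2$ and $V^1=V^3$ in $Z_{(i,\tau i,i)}$ meet transversally along $Z_{(i)}$. This gives the zigzag relations. By functoriality of Gysin maps, each side of a pitchfork relation is a Gysin pullback of the class of a variety $\Gamma$ along a map of smooth varieties. For both sides, the fibre product is the same variety $\Gamma$, based at the initial vertex of the diagram, which lies in $\X_s$. It is smooth. It has the expected dimension, because the generators have the degrees of section~2. So both sides equal its fundamental class.

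\emph{Relation \textup{(R2)}.} On $\Gamma_{ij}$ put $\varepsilon_a=\frac12c_1(V^a/A)$. The dot of a step $V^a\to V^b$ is $\varepsilon_b-\varepsilon_a$. The tangent space at $V^a$ to its line of Lagrangians is $\Lambda^2(V^a/A)^*$. So the divisors $V^0=V^2$ and $V^1=V^3$, which may be empty, have classes $-\varepsilon_0-\varepsilon_2$ and $-\varepsilon_1-\varepsilon_3$. Both commutators in (R2) are therefore
\[
(\varepsilon_0+\varepsilon_2-\varepsilon_1-\varepsilon_3)[\Gamma_{ij}]=[V^1=V^3]-[V^0=V^2].
\]
If $i=j$, the first divisor maps birationally onto the diagonal. If $i=\tau j$, the second maps birationally onto $\Delta_j\times_{\X_s}\Delta_i$, whose class is $\eta_i\epsilon_j$. Indeed, generically $A$ is the intersection of the two distinct Lagrangians, and $x$ then vanishes on $U$ automatically.

\emph{Relation \textup{(R3)}.} Let $c_k(u)=\prod(u-z)$, where $z$ runs over the Chern roots of $T_k$. Integration over $\Delta_i\to\X_s$ sends a polynomial $g(y)$ to the coefficient of $u^{-1}$ in $-g(u)/c_i(-u)$. By Lemma~\ref{step}(2), the normal bundle of $\Delta_i$ has class $T_{\tau i}^*\otimes L^{-1}+\varsigma_iL^{-2}$. Its Euler class is $(2y)^{\varsigma_i}c_{\tau i}(y)$ if $i\ne\tau i$, and $(c_i(y)-c_i(-y))/2y$ if $i=\tau i$. Hence
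\begin{equation}\label{bubble}
\mathcal B_i(u)=-(2u)^{\varsigma_i}\,\frac{c_{\tau i}(u)}{c_i(-u)}.
\end{equation}
Here, for $i\neq\tau i$, we define $f_i(u)$ to be the polynomial part of the right side. The leading term is $-2^{\varsigma_i}(-1)^{n_i(V)}u^{\varsigma_i-\mu_i}$. After division by the leading coefficient, the product relation is clear. The sliding relation follows from Lemma~\ref{step}(2), which says that a step of type $j$ multiplies $c_k(u)$ by $(u+y)^{-\eu jk}(u-y)^{\eu{\tau j}k}$. All Chern classes of positive degree vanish on the affine space $\X_0$.

\emph{Relation \textup{(R4)}.} For $i=\tau i$, the class $\psi_{ii}\eta_i$ lies above the top homology of $\Delta_i$, so it is zero. Let $i\ne\tau i$. The preimage of $\Delta_i$ in $\Gamma_{\tau i,i}$ is the divisor $\Delta_i\times_{\X_s}\Delta_{\tau i}$. Its normal bundle has Chern class $y+y'$, where $y,y'$ are the dots of the two steps out of $V^0$. Since $c_{\tau i}(-y')=0$, the excess bundle has Euler class $(2y)^{\varsigma_i}c_{\tau i}(y)/(y+y')$. Integrating over $\Delta_i$ gives the coefficient of $u^{-1}$ in $\mathcal B_i(u)/(u+y')$. This is $f_i(-y')$, as required.

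\emph{Rescaling.} It remains to correct the leading coefficient in \eqref{bubble}. In a region of weight $\mu$ with Lagrangian $V$, put
\[
\kappa_i=-2^{-\varsigma_i}(-1)^{n_i(V)}\zeta_i(\mu).
\]
If $i=\tau i$, then $\kappa_i=1$ by \eqref{ranks}. If $i\ne\tau i$, then \eqref{zeta} and Lemma~\ref{step}(2) give two facts. First, $\kappa_i\kappa_{\tau i}=-1$. Second, $\kappa_i$ changes sign across a string labelled $i$ or $\tau i$, and is unchanged across any other string.

Choose one vertex $i$ in each $\tau$-orbit of size two. Multiply $\epsilon_i$ and $f_i$ by $\kappa_i$, multiply $\eta_{\tau i}$ and $f_{\tau i}$ by $\kappa_{\tau i}$, and multiply $\psi_{\tau i,i}$ by $-1$. By the second fact together with the first, (R1) is preserved. By the first, (R2) and (R4) are preserved. Every $\mathcal B_k(u)$ now has leading coefficient $\zeta_k(\mu)$.
\end{proof}

Let $\Phi$ denote evaluation of diagrams on $\one$, with these rescaled generators. Over the open set $\mathsf O$ of Lemma~\ref{top}, a variety $\Gamma_{ij}$ with identity strings attached is the inverse image, under a smooth map, of the variety defining a crossing in $\mathcal R$. So $\lead\circ\Phi$ sends dots and crossings to the generators of $\mathcal R$, up to the signs just introduced. These signs change the parameters $Q_{ij}$ into $Q^\imath_{ij}$.

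\begin{proposition}\label{rel2}
Any given instance of \textup{(R5)} or \textup{(R6)}, with identity strings attached on both sides, is respected by $\Phi$ when $R$ and then $N$ are large.
\end{proposition}
\begin{proof}
Let $\delta$ be the difference of the two sides, and let $w$ be the permutation of its leading diagrams. We first show that $y_{w(a)}\delta-\delta y_a=0$ follows from the earlier relations.

By (R2), this element is a combination of crossing-free diagrams and of diagrams obtained by smoothing one crossing. For (R5), a smoothing gives a single crossing or a curl, and a curl is removed by (R1) and (R4). For (R6), it gives a reduced diagram with two crossings or a diagram with a bigon, and a bigon is removed by (R1) and (R5). Bubbles are moved to the right by (R3). So, using only the earlier relations, we can write $y_{w(a)}\delta-\delta y_a$ in terms of the basis in Theorem~\ref{bww}(2). The element is zero in $\UU$. Hence all its coefficients vanish, and by Theorem~\ref{bww}(1) they vanish as a consequence of (R3).

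Now attach identity strings to the right of $\delta$, and evaluate on $\one$. The result intertwines all dots, by the above and by naturality. Its image under $\lead$ is zero, by the relations of $\mathcal R$. So it is zero by Lemma~\ref{top}. We apply this first to (R5) and then to (R6). Attaching strings on the left amounts to applying a functor.
\end{proof}

\begin{theorem}\label{ff}
Fix $r$ and $d$. If $R$ and then $N$ are large, and $s$ is the largest integer below $R/2$, then $\Phi$ induces bijections
\[
\overline{\Hom}{}^k(B_\bi1_\lambda,B_\bj1_\lambda)\longrightarrow\Hom^k_{\mathcal D_s}(B_\bi\one,B_\bj\one),\qquad|\bi|,|\bj|\le r,\quad k\le d,
\]
which are compatible with composition.
\end{theorem}
\begin{proof}
The spaces on the left have finite total dimension. So all identities used in the statement and in this proof follow from finitely many instances of the relations. By Propositions~\ref{rel1} and~\ref{rel2}, $\Phi$ is well defined and respects them.

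Using cups and caps, and enlarging $r$ and $d$, we reduce to morphisms $1_\lambda\to B_\bk1_\lambda$. The two sides have the same dimension, by Theorem~\ref{bww}(2), Proposition~\ref{loops} and Corollary~\ref{homs}. It remains to prove injectivity.

Let $z\ne0$. Among the matchings which occur in $z$, choose one, $D$, with the largest number of crossings. If a chord of $D$ ends at $a$ and another starts at $a+1$, then these chords are disjoint, and composing with a crossing at $a,a+1$ keeps the diagram reduced. Repeating this, we obtain a product $\psi_w$ of crossings such that $\psi_wD$ is reduced and joins the first half of the letters to the second half. By Theorem~\ref{bww}(2), the matching $wD$ occurs in $\psi_wz$, and it has the largest number of crossings among those which occur.

Bend the left half of the strings down with caps. We obtain a morphism $z'$ between words of equal length, in which a permutation diagram occurs. The map $\lead\circ\Phi$ sends the dotted permutation diagrams to a basis of the corresponding part of $\mathcal R$. It kills the other basis diagrams, which we may choose to factor through shorter words. So $\Phi(z')\ne0$, and hence $\Phi(z)\ne0$.
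\end{proof}

\section{Simple modules and icanonical bases}

In this section, 1-morphisms are taken in the graded Karoubi envelope of $\UU$. This is a Krull--Schmidt category, since morphism spaces are finite dimensional in each degree.

\begin{theorem}\label{main}
Let $Q$ be a finite quiver without loops, let $\tau$ be an involution of its vertices with $m_{ij}=m_{\tau j,\tau i}$, and let $\UU$ be the associated 2-iquantum group over $\C$. Let $\lambda\in X^\imath$.
\begin{enumerate}
\item Every indecomposable 1-morphism with source $\lambda$ has a unique shift whose class is an icanonical basis element. Every icanonical basis element $b$ of $\Ud1_\lambda$ is the class of a unique indecomposable $P_b$.
\item $\Hom^k(P_b,P_{b'})=0$ for $k<0$, and $\dim\Hom^0(P_b,P_{b'})=\delta_{bb'}$.
\item The graded multiplicity of $P_{b'}$ in $B_iP_b$ is a sum of quantum integers.
\end{enumerate}
\end{theorem}
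\begin{proof}
The kernel of $\End^0\to\overline{\End}{}^0$ is nilpotent. So we may study decompositions using $\overline{\Hom}$. Fix $r$. Choose $c\geq0$ such that $\overline{\Hom}{}^k$ vanishes for $k<-c$ on all words of length at most $r$. Apply Theorem~\ref{ff} with $d=2c$.

By Proposition~\ref{hecke}, each $B_\bi\one$ with $|\bi|\le r$ is a direct sum in $\mathcal D_s$ of objects $\Sh[e]$, with $\Sh$ simple and not negligible. The graded multiplicities are bar-invariant. If $\Sh[e]$ occurs, then so does $\Sh[-e]$, and this gives a non-zero endomorphism of degree $-2|e|$. Hence $2|e|\le c$.

It follows that the projections onto the summands, and the isomorphisms between shifts of summands, all lie in the range of Theorem~\ref{ff}. So the indecomposable summands of the $B_\bi1_\lambda$ correspond, up to shift, to these sheaves $\Sh$, with the same graded multiplicities. Normalize each indecomposable $P$ so that it corresponds to an unshifted $\Sh$. This is the unique shift whose multiplicities in words are bar-invariant, so it does not depend on our choices. For the normalized indecomposables, (2) follows from Lemma~\ref{quot}, and (3) follows from Proposition~\ref{hecke}. Since $r$ is arbitrary, this applies to all indecomposables.

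The classes $[P]$ form a basis of the integral form of $\Ud1_\lambda$. The antilinear involution which fixes them also fixes every monomial $b_\bi1_\lambda$. The monomials span $\Ud1_\lambda$, so this is the bar involution. Theorem~\ref{bww}(3) and (2) above now give
\[
([P],[P])\in1+t\Z[[t]].
\]
Write $[P]=\sum_bg_b\,b$ with $g_b\in\Z[t,t^{-1}]$. Let $t^e$ be the lowest power which occurs in the $g_b$. The lowest term of $([P],[P])$ is $t^{2e}$ times the sum of the squares of the coefficients of $t^e$. So $e=0$, and exactly one $g_b$ has a non-zero constant term, which is $\pm1$. As all $g_b$ are bar-invariant, $[P]=\pm b$. Every $b$ occurs exactly once, because both families are bases.

Suppose that $[P]=-b$. Then the coefficient of $b$ in every monomial lies in $-\mathbb N[q,q^{-1}]$. The leading term of $b$ is a canonical basis element of $\mathbf f$. It occurs in some monomial $\theta_{i_r}\cdots\theta_{i_1}$, with a non-zero coefficient in $\mathbb N[q,q^{-1}]$, by \cite[14.4.13]{Lus}. This is also the coefficient of $b$ in $b_\bi1_\lambda$, a contradiction.
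\end{proof}

Let $A_\lambda=\bigoplus_{\bi,\bj}\Hom(B_\bi1_\lambda,B_\bj1_\lambda)$. It is a locally unital graded algebra, with idempotents $1_\bi$. Let $L_b$ be the simple head of the projective $A_\lambda$-module attached to $P_b$.

\begin{corollary}\label{chars}
Up to shift, the $L_b$ are all the graded simple $A_\lambda$-modules, and
\[
b_\bi1_\lambda=\sum_b(\dim_q1_\bi L_b)\,b.
\]
Write $b=\sum_\bi g_{b,\bi}\,b_\bi1_\lambda$ with $g_{b,\bi}\in\mathbb Q(q)$. If $M$ is a graded $A_\lambda$-module with all $1_\bi M$ finite dimensional, then
\[
[M:L_b]_q=\sum_\bi g_{b,\bi}\dim_q1_\bi M.
\]
In particular, these formulae give the simple characters and the graded decomposition numbers of every graded quotient of $A_\lambda$.
\end{corollary}
\begin{proof}
The graded dimension of $1_\bi L_b$ is the graded multiplicity of $P_b$ in $B_\bi1_\lambda$, which is bar-invariant. So the first formula follows from Theorem~\ref{main}. The second follows from it and from $\dim_q1_\bi M=\sum_b[M:L_b]_q\dim_q1_\bi L_b$.
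\end{proof}

We end with some comments on the scope of the result.

\begin{remark}
\begin{enumerate}
\item By Theorem~\ref{main}, the structure constants of the icanonical basis lie in $\mathbb N[q,q^{-1}]$, and those for multiplication by a generator are sums of quantum integers. If $Q$ is the disjoint union of a quiver and its opposite, then $\UU$ is the Kac--Moody 2-category, and we recover the multiplicative part of the positivity theorem of \cite{FH}.
\item For a cyclotomic Birman--Murakami--Wenzl algebra with quantum parameter $v$, the relevant quiver has arrows $z\to v^2z$ and involution $\tau z=z^{-1}$. It satisfies our hypothesis for every root of unity $v^2\ne1$. To apply Corollary~\ref{chars} to these algebras, one needs the quantum analogue of the isomorphisms in \cite{GRS,GRSW,BSW}. A case of it is announced in \cite{GRS}. We do not prove it here.
\item If two $\tau$-fixed vertices are joined by an odd number of edges, as in split type $A_2$, then $\tau$ reverses no orientation. Self-dual representations are then not available, and our argument does not apply.
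\end{enumerate}
\end{remark}

\end{document}
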